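# Effective and uniform bounds in the André–Oort theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a subvariety of an $n$-dimensional Shimura variety, cut out by equations of degree at most $\delta$. If the coefficients lie in a number field of degree $d$, we prove that $V$ has at most $C\delta^n(\log 3d\delta)^C$ maximal special subvarieties, all of discriminant at most $(2d\delta)^C$. The exponent $n$ is optimal. For arbitrary complex coefficients, we prove that there are at most $(2\delta)^C$. The constant $C$ is effective and depends only on the Shimura variety. The analytic input is the recent zero-free half-plane for Dedekind zeta functions.

## 1. Introduction

Ullmo and Yafaev [UY1] bounded Galois orbits of special points from below, in general under GRH. Their aim was the André–Oort conjecture: a subvariety $V$ of a Shimura variety has finitely many maximal special subvarieties. This is now a theorem [PST]. We give effective bounds for the number and the complexity of these subvarieties.

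### 1.1 Notation

Let $(G,X)$ be a Shimura datum with $G$ adjoint of dimension $r$ and reflex field $E\subset\overline{\mathbb Q}\subset\mathbb C$. We regard $G\subset GL(\mathfrak g)$ and $\mathfrak g\subset\operatorname{End}\mathfrak g$. Fix a lattice $\Lambda\subset\mathfrak g$. Let $K$ be an open subgroup, of index $i_K$, of the stabilizer of $\hat\Lambda=\Lambda\otimes\hat{\mathbb Z}$ in $G(\mathbb A_f)$. Assume that $K$ acts trivially on $\Lambda/3\Lambda$, so that it is neat. Section 7 removes these restrictions on $G$ and $K$.

Put $S=\mathrm{Sh}_K(G,X)$ and $n=\dim S\ge1$. Embed the Baily–Borel compactification $\bar S$ in $\mathbb P^N$ over $E$ by a power $L$ of the log canonical bundle. Take the power high enough that every section of $L^j$, $j\ge1$, is the restriction of a form of degree $j$.

A *special subdomain* $D\subset X$ is a component of a Shimura subdatum. We write $H$ for its generic Mumford–Tate group. The *special subvarieties* are the images $Z=[D,g]$ of the sets $D\times\{g\}$. We write $\mathcal M(V)$ for the set of maximal special subvarieties of $V$, and $\deg_EZ=[E(Z):E]\deg Z$.

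Given $g$, an endomorphism of $\mathfrak g$ is *integral* if it preserves $\Lambda_g=\mathfrak g\cap g\hat\Lambda$. We use two measures of complexity.

* $\operatorname{disc}Z$ is the absolute discriminant of the trace form on the lattice of integral elements of $\operatorname{Lie}H$.
* For $x\in X$, let $Y_x=d\mu_x(1)\in\mathfrak g_{\mathbb C}$ be the Hodge grading operator. Its eigenvalues are $0,\pm1$. For a special point $s=[x,g]$, let $\Delta(s)$ be the least positive integer such that $\Delta(s)Y_x$ has algebraic integer entries in a basis of $\Lambda_g$.

A power of $2\Delta(s)$ bounds the discriminant and index used in [UY1]; see Remark 2.2.

The letter $C$ denotes positive constants that may change from line to line. They are effectively computable from $r$, $N$, $\deg S$, $i_K$ and the discriminant of the trace form on $\mathfrak g\cap\operatorname{End}\Lambda$.

### 1.2 Results

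**Theorem A (effective André–Oort).** *Let $V\subset S$ be cut out by forms of degree at most $\delta$ over a number field of degree $d$. Let $W$ run over the irreducible components of $V$. Then*
$$\sum_{Z\in\mathcal M(V)}\delta^{\dim Z}\deg Z\ \le\ C(\log 3d\delta)^C\sum_W\delta^{\dim W}\deg W\ \le\ C\delta^n(\log 3d\delta)^C .$$
*Every $Z\in\mathcal M(V)$ satisfies $\operatorname{disc}Z\le(2d\delta)^C$ and contains a special point $s$ with $\Delta(s)\le(2d\delta)^C$.*

Thus, up to logarithms, the special locus obeys the same Bézout bound as $V$ itself. The exponent $n$ cannot be lowered: if $P$ is a Hilbert class polynomial of degree $\delta$, the equations $P(x_1)=\dots=P(x_n)=0$ over $\mathbb Q$ define $\delta^n$ special points of $Y(1)^n$.

**Theorem B (uniform André–Oort).** *Let $V\subset S$ be cut out by forms of degree at most $\delta$ with arbitrary complex coefficients. Then*
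$$\sum_{Z\in\mathcal M(V)}\deg Z\le(2\delta)^C .$$

For example, an irreducible non-special curve of degree $\delta$ in $\mathbb C^2$ contains at most $(2\delta)^C$ pairs of singular moduli, with $C$ absolute and effective.

Both proofs use the following extension of the Galois bound of [UY1] to all dimensions.

**Theorem C.** *Every special subvariety $Z$ contains a special point $s$ with $[E(Z,s):E(Z)]\le(2\deg Z)^C$. Moreover $\Delta(s)$ and $\operatorname{disc}Z$ are at most $(2\deg_EZ)^C$.*

We do not compute $C$ numerically. We do not know whether the exponent in Theorem B can be reduced to $n+\varepsilon$.

### 1.3 Previous results

*Finiteness.* Galois bounds for special points are in [UY1, Ts1, Ts2, BSY, PST]. André–Oort was proved under GRH in [KY, UY3]. It was proved unconditionally for $Y(1)^n$ in [Pi], for $\mathcal A_g$ in [Ts2], and in general in [PST]. These unconditional proofs are ineffective.

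*Effectivity.* Effective results were known for plane curves [Kü, BMZ], for linear subvarieties of $Y(1)^n$ [BK], and for certain hypersurfaces [Bi1]. Fowler [Fo] recently obtained explicit height-independent bounds for the hypersurfaces $\sum a_ix_i^m=b$. Binyamini obtained polynomial bounds in $Y(1)^n$ with an ineffective constant [Bi2], and an effective point-counting theorem [Bi3]. In general Shimura varieties, [DJK] effectively bounds the degrees of the "non-facteur" members of $\mathcal M(V)$.

*Uniformity.* Scanlon's automatic uniformity [Sc1] bounds $\#\mathcal M(V)$ in terms of $\delta$, but ineffectively and with no growth rate. Sharp bounds were known for the analogous problem of torsion cosets in tori [AV, Ma].

Inserting the new zero-free half-plane into the earlier methods is a natural route to some effective statement. However, the usual induction with Hecke translates squares the degree at each step, and its bounds depend on the field of definition. To our knowledge, the exponent $n$ in Theorem A for general $V$, and Theorem B even for plane curves, were not known even under GRH.

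### 1.4 Inputs and credits

We use the following theorem from the 2026 preprints of Cureton–Thorner [CT, Theorem 1.1] and, in a stronger form, Liu [Li, Main theorem]. Both build on [OAI].

**Zero-free half-plane.** *For every number field $F$, $\zeta_F$ has no zero with real part greater than $31/32$.*

It enters only through Lemma 2.3, and any fixed half-plane would suffice. Section 3 and Proposition 4.3 do not depend on it. We do not use the André–Oort theorem itself.

Comparing Frobenius with a Hecke correspondence is Edixhoven's idea [Ed]. Qualitative versions of Theorem 3.4 go back to Moonen [Mo2]; see also [Sc2]. The double induction in its proof is adapted from Amoroso–Viada [AV]. Proposition 4.1 is a variant of [UY1, §6]. Related comparisons of volume and discriminant appear in [EMMV]. The incidence variety in §6 comes from automatic uniformity [Sc1].

## 2. Preliminaries

### 2.1 Standard facts

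General references are [Mi, Mo1].

**(S1)** A special subdomain is totally geodesic and homogeneous under $H^{\rm der}(\mathbb R)^+$, and $H^{\rm der}$ has no compact $\mathbb Q$-simple factor. Nonempty intersections of special subdomains are special. If $Z$ is special, so are the analytic components of $\{x:[x,g]\in Z\}$. In a product of Shimura data, a special subdomain projects submersively onto a special subdomain. The fibres are connected and of constant dimension, and the fibres over special points are special. Special subvarieties are defined over $\overline{\mathbb Q}$ and contain dense sets of special points.

**(S2)** The normalization of $Z=[D,g]$ is $\Gamma_D\backslash D$, where $\Gamma_D$ is the stabilizer of $D$ in $G(\mathbb Q)\cap gKg^{-1}$. The degree of $Z$ is computed by the invariant Chern form of $L$ [Mu]. So $\operatorname{vol}(\Gamma_D\backslash D)\le C\deg Z$ for the Killing metric of $X$.

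**(S3)** Let $W\subset S$ be irreducible. If an analytic component of its preimage is algebraic in the Harish-Chandra realization, then $W$ is weakly special [UY2]. A weakly special subvariety containing a special point is special [Mo1].

**(S4)** (Bézout.) Let $U$ be a projective variety of pure dimension $l$ with an ample bundle $\mathcal L$. The components $W$ of the common zero set of any sections of $\mathcal L^\delta$ satisfy $\sum\delta^{\dim W}\deg W\le\delta^l\deg U$.

**(S5)** For $q\ge1$, put $\Omega_q=\{m\in G(\mathbb A_f):qm^{\pm1}\in\operatorname{End}\hat\Lambda\}$. Let $S_q$ be the Hecke correspondence whose points $[x,g,g']$ are the $G(\mathbb Q)$-classes of triples $(x,gK,g'K)$ with $g^{-1}g'\in\Omega_q$. Its two projections $\pi_1,\pi_2$ to $S$ are finite étale and defined over $E$. They extend to finite maps of Baily–Borel compactifications, with $\pi_1^*L=\pi_2^*L$. Counting lattices between $q\Lambda$ and $q^{-1}\Lambda$ gives $\deg\pi_1\le i_Kq^{2r^2}$.

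### 2.2 Good primes

Let $s=[x,g]$ be special. The Galois conjugates of $Y_x$ commute and span the Lie algebra of the torus $\mathrm{MT}(x)$ over $\overline{\mathbb Q}$. Their entries generate its splitting field $F_x$. This field is Galois of degree at most $C$, and it contains the reflex field of every subdatum through $x$.

Call a prime $p$ **good for $s$** if $p\nmid2\Delta(s)$ and $p$ splits completely in $F_x$. We then call $s$ a *$p$-good point*.

For each $p$, fix an embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_p$. Fix also an element $\sigma_p$ of the decomposition group that lifts the local Artin symbol of $p$, normalized as in the definition of canonical models. Note that $\sigma_p$ does not depend on $s$.

**Lemma 2.1.**

(a) *$F_x$ is unramified outside $2\Delta(s)$. Hence $|\operatorname{disc}F_x|\le(2\Delta(s))^C$.*

*Now suppose that $p$ is good for $s$.*

(b) *The element $a_p=p^{Y_x}\in\mathrm{MT}(x)(\mathbb Q_p)$ satisfies $g^{-1}a_pg\in\Omega_p$. Moreover $\sigma_p[x,g']=[x,a_pg']$ for all $g'$ and at every level.*

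(c) *If a special subvariety $Z$ contains $s$, then $p$-good points are dense in $Z$. We then say that $p$ is good for $Z$.*

(d) *Let $V$ be defined over $k\supset E$, and let $s\in Z\in\mathcal M(V)$. Then the conjugates of $Z$ over $kF_x$ lie in $\mathcal M(V)$, and $p$ is good for them.*

*Proof.* (a) Let $\tau$ lie in the inertia group at $\mathfrak p\nmid2\Delta(s)$, and let $Y$ be a conjugate of $Y_x$. Then $Y-\tau Y$ is semisimple. Its eigenvalues are integers in $[-2,2]$ divisible by $\mathfrak p$, so $Y=\tau Y$.

(b) The eigenprojectors $(Y_x^2\pm Y_x)/2$ and $1-Y_x^2$ are $p$-integral, which gives the first claim. The second is the reciprocity law for the idèle of $F_x$ that equals $p$ at the chosen place and $1$ elsewhere.

(c) Write $Z=[D,g]$ with $x\in D$. By weak approximation, the rational points $h$ of the simply connected cover of $H^{\rm der}$ that preserve $\Lambda_g\otimes\mathbb Z_p$ are dense in its real points. Each $[hx,g]$ is $p$-good.

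(d) If $\tau$ fixes $F_x$, then $\tau s=[x,tg]$ with $t\in\mathrm{MT}(x)(\mathbb A_f)$. As $t$ commutes with $Y_x$, the point $\tau s$ is $p$-good. By functoriality of canonical models, $\tau$ maps the special subvarieties through $s$ bijectively to those through $\tau s$. ∎

**Remark 2.2.** The projectors onto the weight spaces of $T=\mathrm{MT}(x)$ have a common denominator $b\le(2\Delta(s))^C$. An element of the maximal compact subgroup $K_T^m\subset T(\mathbb A_f)$ whose weights are all $\equiv1\bmod b$ is therefore integral. Hence
$$|\operatorname{disc}F_x|\cdot[K_T^m:K_T^m\cap gKg^{-1}]\le(2\Delta(s))^C.$$

**Lemma 2.3.** *There is an effective absolute constant $c_0$ with the following property. Let $F/\mathbb Q$ be Galois, let $a\ge1$ be an integer, and put $\ell=\log(3a|\operatorname{disc}F|)$. If $R\ge c_0\ell^{64}$, then at least $\sqrt R$ primes $p\le R$ with $p\nmid a$ split completely in $F$.*

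*Proof.* Minkowski's bound gives $[F:\mathbb Q]\ll\ell$. The zero-free half-plane and the standard expansion of $\zeta_F'/\zeta_F$ over nearby zeros [LO, §5] give
$$\frac{\zeta_F'}{\zeta_F}\Big(\frac{63}{64}+it\Big)\ll\ell\log(|t|+2).$$
Shift the contour in the Mellin integral with kernel $R^w/(w(w+1))$ to this line. We obtain
$$\sum_{N\mathfrak p^j\le R}\Big(1-\frac{N\mathfrak p^j}R\Big)\log N\mathfrak p=\frac R2+O(\ell R^{63/64}).$$
Each rational prime contributes $O(\ell\log R)$. Discard the $O(\sqrt R+\ell)$ primes that are at most $\sqrt R$ or divide $a\operatorname{disc}F$. The remaining primes that contribute split completely, and there are $\gg R/(\ell\log R)$ of them. ∎

## 3. A Bézout bound at one prime

Fix $p$. Write $\sigma=\sigma_p$ and $\kappa=2N^2i_Kp^{2r^2}$. We may assume that $p$-good points exist, so $\sigma$ fixes $E$. Varieties and forms in this section are over $\overline{\mathbb Q}$.

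**Lemma 3.1.** *Let $W\subset S$ be irreducible and smooth at a $p$-good point $s=[x,g]$. If $\pi_1^{-1}W$ and $\pi_2^{-1}\sigma W$ agree near $[x,g,a_pg]\in S_p$, then $W$ is special.*

*Proof.* Write $a=a_p$, and let $W(g')$ be the germ at $x$ of $\{x':[x',g']\in W\}$. The hypothesis is an algebraic condition, so we may apply $\sigma^j$ to it. By Lemma 2.1(b), this gives
$$(\sigma^jW)(a^jg)=(\sigma^{j+1}W)(a^{j+1}g)\qquad(j\ge0).$$
Choose $l\ge1$ such that $\sigma^l$ fixes $W$ and $s$. There is then $\gamma\in G(\mathbb Q)$ with $\gamma x=x$ and $a^lg\in\gamma gK$. Consequently
$$W(g)=W(a^lg)=\gamma W(g).$$

Since $\gamma$ fixes $x$, it commutes with $Y_x$. At $p$ we have $\gamma=p^{lY_x}u$, where $u$ commutes with $Y_x$ and is an automorphism of a lattice. So the eigenvalues of $\gamma$ on the eigenspace $Y_x=j$ all have $p$-adic valuation $lj$.

The Harish-Chandra realization centred at $x$ identifies the component $X^+\ni x$ with a convex domain in one of the eigenspaces $Y_x=\pm1$. There $\gamma$ acts linearly. By the previous paragraph, its spectra on homogeneous polynomials of different degrees are disjoint. The ideal of $W(g)$ is $\gamma$-stable. It is therefore homogeneous modulo every power of the maximal ideal, and hence homogeneous.

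So $W(g)$ is a smooth cone, that is, the germ of a linear subspace $A$. Then $A\cap X^+$ is an algebraic component of the preimage of $W$, and (S3) applies. ∎

The next lemma is of the type proved by Chardin and Philippon [CP].

**Lemma 3.2.** *Let $W\subset\mathbb P^N$, of codimension $c\ge1$, be an irreducible component of a set cut out by forms of degree at most $e$. Then there are forms $f_1,\dots,f_c$ of degree $Ne$ that vanish on $W$ and have a $c\times c$ Jacobian minor not identically zero on $W$.*

*Proof.* Let $\mathfrak a$ be the ideal sheaf generated by the given forms. Let $\lambda\le c$ be its log canonical threshold at the generic point of $W$. At the threshold the multiplier ideal is radical, so $\mathcal J=\mathcal J(\mathfrak a^\lambda)$ equals the ideal of $W$ near that point.

Nadel vanishing [La, §9.4] gives $H^i(\mathcal J(t))=0$ for $i>0$ and $t+N+1>\lambda e$. Thus $\mathcal J$ is $Ne$-regular, and $\mathcal J(Ne)$ is globally generated [La, §1.8]. Choose $c$ sections that generate it at the generic point of $W$. ∎

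**Lemma 3.3.** *Let $W\subset S$ be irreducible and not special. Suppose that its closure is a component of a subset of $\mathbb P^N$ cut out in degree at most $e$. Then some form of degree at most $\kappa e$ vanishes at all $p$-good points of $W$, but not identically on $W$.*

*Proof.* Take $f_1,\dots,f_c$ and a minor $J$ from Lemma 3.2. Where $J\ne0$, the variety $W$ is smooth and is locally the zero set of the $f_i$.

Let $f$ be a general linear combination of the $\sigma f_i$. Then $\pi_2^*f$ vanishes on a component of $\pi_1^{-1}W\subset S_p$ only if all the $\pi_2^*\sigma f_i$ do. Let $j$ be the number of points in a general fibre of $\pi_1^{-1}W\to W$ at which $\pi_2^*f\neq0$.

Let $\Phi$ be the $j$-th elementary symmetric function of the values of $\pi_2^*f$ on the fibres of $\pi_1$. By (S5) and the normality of $\bar S$, it is a form of degree $jNe$. It is not identically zero on $W$.

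Let $s=[x,g]\in W$ be $p$-good with $J(s)\ne0$. Over a small neighbourhood of $s$ in $W$, the cover $\pi_1$ splits into sheets. On exactly $j$ sheets $\pi_2^*f$ is not identically zero, and $\Phi$ is the product of these $j$ functions.

The sheet through $[x,g,a_pg]$ is one of these $j$. Otherwise $\pi_2$ would map it into the zero set of the $\sigma f_i$, which near $\sigma s$ is the smooth variety $\sigma W$. The dimensions agree, so Lemma 3.1 would make $W$ special.

Since $f(\sigma s)=0$, it follows that $\Phi(s)=0$. The form $J\Phi$ has the required properties. ∎

**Theorem 3.4.** *Let $V\subset S$ be cut out over $\overline{\mathbb Q}$ in degree at most $\delta$, with components $W$. Put $\theta=\delta\kappa^{n+1}\deg S$. Then*
$$\sum_{\substack{Z\in\mathcal M(V)\\ p\text{ good for }Z}}\delta^{\dim Z}\deg Z\ \le\ (\theta/\delta)^n\sum_W\delta^{\dim W}\deg W\ \le\ \theta^n\deg S .$$

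For fixed $S$ we have $\theta/\delta\le p^C$. The bound does not involve the field of definition of $V$.

*Proof.* We first prove a claim.

*Claim.* Let $U\subset V$ be irreducible and contained in no special subvariety of $V$. Then some form of degree at most $\theta$ vanishes at the $p$-good points of $U$, but not identically on $U$.

Suppose not. For $0\le j\le n+1$, put $e_j=\delta\kappa^j\deg S$. Let $V_j\subset\mathbb P^N$ be the zero set of all forms of degree at most $e_j$ that vanish on $U$. Since $\bar S$ is cut out in degree $\deg S$, we have $V_j\subset\bar S$ and $V_j\cap S\subset V$.

Let $j\le n$, and let $W'$ be a component of $V_j$ containing $U$. Then $W'\cap S$ is not special. Lemma 3.3 gives a form of degree at most $e_{j+1}$ that is nonzero on $W'$ and vanishes at the $p$-good points of $U$. By assumption it vanishes on $U$. Hence $W'\not\subset V_{j+1}$.

So the largest dimension of a component of $V_j$ containing $U$ decreases strictly with $j$. It starts at $n$ or less and decreases $n+1$ times, which is impossible. This proves the claim.

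Now start with the list of components of $V$. Whenever a member $U$ lies in no special subvariety of $V$, replace it by the components of its intersection with the zero set of a form given by the claim. The process terminates, and by Bézout it never increases $\sum_U\theta^{\dim U}\deg U$.

Let $Z\in\mathcal M(V)$, with $p$ good for $Z$. By Lemma 2.1(c), $Z$ lies in a member of the list at every stage. Each final member lies in a special subvariety of $V$, so by maximality $Z$ equals a final member. Therefore
$$\sum_Z\theta^{\dim Z}\deg Z\le\sum_W\theta^{\dim W}\deg W.$$
The theorem follows from $\delta\le\theta$ and (S4). ∎

## 4. Proof of Theorem C

### 4.1 Points

**Proposition 4.1.** *Every special point satisfies $\Delta(s)\le(2[E(s):E])^C$.*

*Proof.* Put $f=[E(s):E]$ and $R=\max\{(f+1)^2,\ C(\log3\Delta(s))^{64}\}$. By Lemmas 2.1(a) and 2.3, more than $f$ primes up to $R$ are good for $s=[x,g]$. So two of them, $p\ne q$, satisfy $\sigma_ps=\sigma_qs$.

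This gives $\gamma\in G(\mathbb Q)$ with $\gamma x=x$ and $\gamma a_qg\in a_pgK$. Being rational and fixing $x$, the element $\gamma$ centralizes $\mathrm{MT}(x)$. Thus $\gamma=a_pa_q^{-1}u$, where $u\in gKg^{-1}$ commutes with $Y_x$. In particular $pq\gamma$ is integral.

The stabilizer of $x$ in $G(\mathbb R)$ is compact, so $\gamma$ is semisimple and its eigenvalues $\lambda$ have modulus $1$. Let $e_\lambda$ be its eigenprojectors. At $p$ we have $\gamma=p^{Y_x}u_p$, and $u_p$ has unit eigenvalues. Therefore
$$Y_x=\sum_\lambda v_p(\lambda)\,e_\lambda .$$
By Lagrange interpolation in $pq\gamma$, the nonzero rational integer $\prod_{\lambda\ne\lambda'}pq(\lambda-\lambda')$ is a common denominator for the $e_\lambda$. Hence $\Delta(s)\le(2R^2)^{r^2}$, which implies the proposition. ∎

### 4.2 Positive dimension

Let $Z=[D,g]$ have positive dimension, and put $\mathfrak s=\operatorname{Lie}H^{\rm der}$. Call a quantity *small* if it is at most $(2\deg Z)^C$.

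The Cartan involution at $z\in D$ and the Killing form define an inner product on $\mathfrak g_{\mathbb R}$. Write $\|\cdot\|_z$ for the operator norm and $*$ for the adjoint. The adjoint preserves $\mathfrak g_{\mathbb R}$, $H(\mathbb R)$ and $H^{\rm der}(\mathbb R)$. For $\gamma\in\Gamma_D$ we have $\|\gamma\|_z\le e^{C\operatorname{dist}(z,\gamma z)}$.

**Lemma 4.2.** *For some $z\in D$, the space $\mathfrak s$ has a $\mathbb Q$-basis of integral elements of small norm $\|\cdot\|_z$.*

*Proof.* **Step 1: $\Gamma_D\subset H^{\rm der}(\mathbb Q)$.** The group $\Gamma_D$ lies in the normalizer $N_G(H)$, whose identity component is $H^{\rm der}Z_G(H)^0$. The group $Z_G(H)(\mathbb R)$ fixes $D$ pointwise, so it is compact. Hence $N_G(H)/H^{\rm der}$ has compact real points. The image of $\Gamma_D$ in it is discrete and neat, so it is trivial.

**Step 2: a base point.** There are boundedly many possibilities for $G_D=\operatorname{Aut}(D)^0$. On each irreducible factor of $D$, the metric lies between $1/C$ and $C$ times the Killing metric of that factor. In particular $\operatorname{Ric}\le-c^2$ with $c\ge1/C$.

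We use the Kazhdan–Margulis theorem in Wang's explicit form [Wa]: every discrete subgroup of $G_D$ has a conjugate that meets a fixed explicit neighbourhood of $1$ trivially. It gives a point $z$ whose unit ball in $\Gamma_D\backslash D$ has volume at least $1/C$.

**Step 3: short elements generate a dense subgroup.** For an integer $R\geq1$, let $\Gamma'$ be generated by the $\gamma\in\Gamma_D$ with $\operatorname{dist}(z,\gamma z)\le2R$. Let $v(t)$ be the volume of the ball of radius $t$ about $z$ in $\Gamma'\backslash D$. The ball of radius $R$ injects into $\Gamma_D\backslash D$. Thus $v(R)\le C\deg Z$ by (S2), while $v(1)\ge1/C$.

Suppose that the image of $\Gamma'$ is not Zariski dense in $G_D$. If its Zariski closure is not reductive, it fixes a point at infinity of $D$ (Borel–Tits). If the closure is reductive, it preserves a proper totally geodesic submanifold (Karpelevich–Mostow). Let $\rho$ be a Busemann function of the point in the first case, and the distance to the submanifold in the second.

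In both cases $\rho$ is convex, and its gradient has length $1$ where it is smooth. Along gradient lines, $h=\operatorname{div}\nabla\rho\ge0$ satisfies
$$h'=-\operatorname{Ric}(\nabla\rho,\nabla\rho)-|\operatorname{Hess}\rho|^2\ge c^2-h^2 .$$
Hence $h\ge c$ in the first case and $h\ge c\tanh(c\rho)$ in the second. Put $\xi=\nabla\rho$ or $\xi=\nabla\sqrt{1+\rho^2}$ respectively. This is a smooth $\Gamma'$-invariant vector field with $|\xi|\le1$ and $\operatorname{div}\xi\ge1/C$.

Integrate $\operatorname{div}\xi$ against a $1$-Lipschitz cutoff that equals $1$ on the ball of radius $t$ and $0$ outside the ball of radius $t+1$. This gives $v(t)/C\le v(t+1)-v(t)$. So $v$ grows exponentially, and $R\le C\log(2\deg Z)$.

We may therefore fix $R\le C\log(2\deg Z)$, with a larger $C$, such that $\Gamma'$ is Zariski dense in $G_D$. The Lie algebra of its Zariski closure in $H^{\rm der}$ then contains every noncompact simple factor of $\mathfrak s_{\mathbb R}$. It is rational, so it equals $\mathfrak s$ by (S1). Thus $\Gamma'$ is Zariski dense in $H^{\rm der}$.

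**Step 4: passing to the Lie algebra.** Let $\mathcal A\subset\operatorname{End}\mathfrak g$ be the $\mathbb Q$-span of $\Gamma'$. It has a basis of words of length at most $r^2$ in the generators, and these are integral and small. By density, $\mathcal A$ contains $\mathfrak s$ and $\mathcal A_{\mathbb R}$ is $*$-stable.

Let $\mathrm{pr}$ be the projection of $\operatorname{End}\mathfrak g$ onto the trace-orthogonal complement of $\mathfrak g$. It commutes with $*$ and with conjugation by $G$. So it has bounded norm, and its denominator on $\operatorname{End}\Lambda_g$ is independent of $g$.

The form $\operatorname{tr}(\mathrm{pr}(a)\,\mathrm{pr}(b))$ on $\mathcal A$ has kernel $\mathfrak s'=\mathcal A\cap\mathfrak g$, as one sees by taking $b=a^*$. Its matrix in our basis has small entries and bounded denominator. By Cramer's rule, $\mathfrak s'$ has a small integral basis.

Every element of $\mathcal A$ preserves the subspace $\mathfrak s\subset\mathfrak g$, so $\mathfrak s'$ normalizes $\mathfrak s$. Hence $\mathfrak s'=\mathfrak s\oplus\mathfrak z$, where $\mathfrak z$ commutes with $\mathfrak s$. Then $\mathfrak z$ is central in $\mathcal A$, and $[\mathfrak s',\mathfrak s']=\mathfrak s$. Brackets of basis elements give the required basis. ∎

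**Proposition 4.3.** *$Z$ contains a special point $s=[x,g]$ with $x\in D$, $\operatorname{dist}(x,z)\le C$ and $[E(Z,s):E(Z)]$ small.*

*Proof.* We construct $s$ as an isolated fixed point on $Z$ of a Hecke correspondence of small degree.

**Step 1: an elliptic element.** Let $\mathfrak s_{\mathbb R}=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition at $z$. Let $A_0\in\mathfrak k$ be the $\mathfrak s$-component of $iY_z$. It acts on $\mathfrak p$ as a complex structure. The map
$$\mathfrak p\times\mathfrak k\to\mathfrak s_{\mathbb R},\qquad(P,B)\mapsto\operatorname{Ad}(e^P)(A_0+B)$$
therefore has an isometric derivative at $0$, and it has bounded second derivatives nearby. By the inverse function theorem, every element within $1/C$ of $A_0$ lies in the isotropy algebra of a point of $D$ at bounded distance from $z$.

Let $w$ be the number of distinct weights of a Cartan subalgebra of $\mathfrak s_{\mathbb C}$ on $\mathfrak g_{\mathbb C}$. The polynomial $\det(\operatorname{tr}A^{i+j})_{0\le i,j<w}$ on $\mathfrak s$ has bounded degree. It is nonzero exactly when $A$ has $w$ distinct eigenvalues.

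Round $(2\deg Z)^CA_0$, with $C$ large, to the lattice spanned by the basis of Lemma 4.2. Then add a bounded integer combination of that basis to avoid the zeros of this polynomial. We obtain a small integral $A\in\mathfrak s$ with $w$ distinct eigenvalues. It lies in the isotropy algebra of some $x\in D$ with $\operatorname{dist}(x,z)\le C$.

Thus $A$ is regular semisimple. Its connected centralizer $T$ in $H^{\rm der}$ is a maximal $\mathbb Q$-torus, and $A$ separates the weights of $T$ on $\mathfrak g$. Since $Y_x$ commutes with $A$, the cocharacter $\mu_x$ factors through $T\cdot Z(H)^0$. So $x$ is special, and $T(\mathbb Q)$ fixes it.

**Step 2: a rational rotation.** The eigenvalues of $A$ generate a Galois field $F$ of bounded degree that splits $T$. A bounded integer combination $\omega$ of them is a primitive element, and its conjugates are small. Let $\nu$ be the sum of the positive coroots of $T$. For an integer $j\ne-\omega$, put
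$$t=\prod_{\tau\in\operatorname{Gal}(F/\mathbb Q)}(\tau\nu)(j+\tau\omega)\in T(\mathbb Q).$$
For each root $\alpha$, the value $\alpha(t)=\prod_\tau(j+\tau\omega)^{\langle\alpha,\tau\nu\rangle}$ is a nonconstant rational function of $j$ of bounded degree. Choose $|j|\le C$ such that $\alpha(t)\ne1$ for all roots. The tangent space of $D$ at $x$ is a sum of root spaces, so $x$ is an isolated fixed point of $t$ on $D$.

The eigenvalues of $t^{\pm1}$ have denominators dividing a bounded power of $N_{F/\mathbb Q}(j+\omega)$. The weight projectors of $T$ are the eigenprojectors of $A$, so they also have a small common denominator. Hence $g^{-1}tg\in\Omega_q$ for a small $q$.

**Step 3: counting conjugates.** Let $Z^\nu$ be the normalization of $Z$, and form $Z^\nu\times_{S,\pi_1}S_q$. The locus $\pi_1=\pi_2$ in it is defined over $E(Z)$. Near the point $(x,[x,g,tg])$, this locus is the fixed set of $t$ in $D$. So that point is isolated in it.

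The locus is cut out by the sections $\pi_1^*X_a\,\pi_2^*X_b-\pi_1^*X_b\,\pi_2^*X_a$ of $\pi_1^*L^2$, where the $X_a$ are the projective coordinates. By (S4) and (S5), it has at most $2^ni_Kq^{2r^2}\deg Z$ isolated points. Galois permutes them, so this number bounds $[E(Z,s):E(Z)]$. ∎

### 4.3 Conclusion

Take $s$ from Proposition 4.3, or $s=Z$ if $Z$ is a point. Proposition 4.1 gives $\Delta(s)\le(2\deg_EZ)^C$.

It remains to bound $\operatorname{disc}Z$. We have $\operatorname{Lie}H=\mathfrak s+\operatorname{Lie}\mathrm{MT}(x)$. By Minkowski's second theorem and Lemma 2.1(a), $F_x$ has a $\mathbb Q$-basis of algebraic integers $\omega_i$ whose conjugates are at most $(2\Delta(s))^C$ in modulus. The elements $\operatorname{Tr}_{F_x/\mathbb Q}(\omega_i\Delta(s)Y_x)$ are integral and span $\operatorname{Lie}\mathrm{MT}(x)$. Every conjugate of $Y_x$ is self-adjoint of norm $1$ at $x$, so these elements have norm at most $(2\Delta(s))^C$.

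Together with Lemma 4.2, this gives an integral $\mathbb Q$-basis of $\operatorname{Lie}H$ with norms at most $(2\deg_EZ)^C$ at $x$. Its Gram determinant for the trace form is a nonzero multiple of $\operatorname{disc}Z$. This proves Theorem C. ∎

Lemmas 2.1(a) and 2.3 now give the following.

**Corollary 4.4.** *Every special subvariety $Z$ has a good prime $p\le C(\log(3\deg_EZ))^{64}$.*

## 5. Proof of Theorem A

We may assume that the coefficient field $k$ contains $E$. Let $Z\in\mathcal M(V)$ and put $u=[k(Z):k]\deg Z$, so that $\deg_EZ\le du$. By Corollary 4.4, $Z$ has a good prime $p\le C(\log3du)^{64}$.

By Lemma 2.1(d), at least $[k(Z):k]/C$ conjugates of $Z$ are counted in Theorem 3.4. Hence
$$u\le Cp^C\delta^n\le C\delta^n(\log3du)^C .$$
It follows that $du\le(2d\delta)^C$. Theorem C now gives the bounds for $\operatorname{disc}Z$ and $\Delta(s)$.

It also follows that every $Z\in\mathcal M(V)$ has a good prime $p\le C(\log3d\delta)^{64}$. Summing Theorem 3.4 over these primes gives the first inequality of Theorem A. The second is (S4). ∎

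## 6. Proof of Theorem B

The members of $\mathcal M(V)$ can now have arbitrarily large discriminants, and they need not have small good primes. We will deform $V$, together with all of $\mathcal M(V)$, to a variety for which they do.

### 6.1 Powers of $S$

Give $S^m$ the Segre embedding and the lattice $\Lambda^m$. It satisfies the hypotheses of §1.1, with parameters $mn$, $mr$, $(N+1)^m-1$ and $i_K^m$, and its degree is at most $(2m)^{Cm}$. In this section $C$ depends on $S$ but not on $m$.

For $S^m$, the last bound in Theorem 3.4 is at most
$$(p\delta)^{Cm^4}.\tag{1}$$

We use two facts about degrees. Projection to a subset of the factors does not increase the degree of an irreducible subvariety. A fibre of such a projection is a linear section, so the sum of the degrees of its components is at most the degree of the subvariety.

**Lemma 6.1.** *Every special $P\subset S^m$ contains a special point $y$ with $[E(y):E]\le(2\deg_EP)^{Cm}$.*

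*Proof.* By Theorem C, the first projection of $P$ contains a special point $y_1$ of degree at most $(2\deg P)^C$ over $E(P)$. A component of the fibre over $y_1$ is special in $S^{m-1}$ and has degree at most $\deg P$. It is defined over an extension of $E(P,y_1)$ of degree at most $\deg P$. Repeat with this component. ∎

**Lemma 6.2.** *Let $I\subset S^m$ be cut out over $E$ in degree at most $\delta$. Then every $P\in\mathcal M(I)$ satisfies $\log\deg_EP\le Cm^5\log2\delta$.*

*Proof.* Put $u=\deg_EP$ and take $y=(y_1,\dots,y_m)$ from Lemma 6.1. Proposition 4.1 gives $\Delta(y_j)\le(2u)^{Cm}$ for each $j$.

The splitting field $F$ of $y$ is the compositum of those of the $y_j$. So $[F:\mathbb Q]\le C^m$ and $\log|\operatorname{disc}F|\le C^m\log2u$. By Lemma 2.3, $y$ has a good prime $p\le C^m(\log3u)^{64}$.

Lemma 2.1(d) and (1) give $u\le C^m(p\delta)^{Cm^4}$. Thus
$$\log u\le Cm^4(m+\log\delta+\log\log3u),$$
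and the lemma follows. ∎

### 6.2 The deformation

Call a quantity *moderate* if it is at most $\exp((2\delta)^C)$.

**Step 1: an incidence variety.** We may assume that $V$ contains a special point. Replace $V$ by the zero set of all forms of degree $\delta$ that vanish at its special points. This does not change $\mathcal M(V)$, and $V$ is now defined over $\overline{\mathbb Q}$. By Theorem A, $\mathcal M(V)$ is finite. Write its members as $Z_i=[D_i,g_i]$.

Choose special points $a_1,\dots,a_M\in V$ whose evaluation functionals on $H^0(\bar S,L^\delta)$ form a basis for the span of the functionals of all special points of $V$. Then $M\le h^0(L^\delta)\le(2\delta)^C$. Write $a=(a_1,\dots,a_M)=[\alpha,g]\in S^M$.

Let $I\subset S^M\times S$ be the locus where the $M+1$ evaluation functionals are dependent. It is cut out over $E$ by minors, which have degree $\delta$ in the Segre embedding. For $y\in S^M$ near $a$, its fibre $V(y)$ is the zero set of the forms of degree $\delta$ that vanish at $y_1,\dots,y_M$. In particular $V(a)=V$.

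Choose $P_i\in\mathcal M(I)$ containing $\{a\}\times Z_i$. By Lemma 6.2, $\deg_EP_i$ is moderate. Write $P_i=[\mathcal D_i,(g,g_i)]$ with $\mathcal D_i\supset\{\alpha\}\times D_i$.

Let $\mathcal B_i\subset X^M$ be the projection of $\mathcal D_i$. For $\eta\in\mathcal B_i$, let $D_i(\eta)$ be the fibre over $\eta$, and put $Z_i(\eta)=[D_i(\eta),g_i]$. Maximality of $Z_i$ gives $D_i(\alpha)=D_i$.

**Step 2: a common base.** The intersection $\mathcal B=\bigcap_i\mathcal B_i$ is a special subdomain containing $\alpha$. We claim that $B=[\mathcal B,g]$ has moderate $\deg_E$.

By dimension, $\mathcal B$ is already the intersection over a set $J$ of at most $nM+1$ indices. Let $B_i^\nu$ be the normalization of $[\mathcal B_i,g]$, the projection of $P_i$. Consider the fibre product of the $B_i^\nu$, $i\in J$, over $S^M$. It is defined over a field of moderate degree.

Inside $\prod_{i\in J}B_i^\nu$, it is cut out by sections of the exterior product of the polarizations. The degree of that product variety is at most $(nM|J|)!\prod_{i\in J}\deg P_i$, which is moderate. By (S4), the number and the degrees of the components of the fibre product are moderate.

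At the point defined by $\alpha$, the germ of the fibre product is the germ of $\mathcal B$. So $B$ is the image of one of its components. This proves the claim.

**Step 3: fibres with small good primes.** By Lemma 6.1, there is a special point $b=[\beta,g]$ of moderate degree with $\beta\in\mathcal B$.

All components of the fibre of $P_i$ over $b$ have the same dimension, so $Z_i(\beta)$ is one of them. Hence $\deg_EZ_i(\beta)$ is moderate. By Corollary 4.4, there are primes
$$p_i\le(2\delta)^C$$
and $p_i$-good points $[w_i,g_i]$ with $w_i\in D_i(\beta)$.

**Step 4: moving back towards $a$.** Let $\mathcal H$ be the simply connected cover of the derived generic Mumford–Tate group of $\mathcal B$. The special subdomain $\mathcal D_i\cap(\mathcal B\times X)$ surjects onto $\mathcal B$. The corresponding surjection of simply connected derived groups splits over $\mathbb Q$. So there is a $\mathbb Q$-homomorphism $\rho_i:\mathcal H\to G$ such that $\rho_i(h)D_i(\beta)=D_i(h\beta)$ for all $h\in\mathcal H(\mathbb R)$.

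Consider the $h\in\mathcal H(\mathbb Q)$ such that $\rho_i(h)$ preserves $\Lambda_{g_i}\otimes\mathbb Z_{p_i}$ for every $i$. By weak approximation they are dense in $\mathcal H(\mathbb R)$, which acts transitively on $\mathcal B$. For such $h$, the point $[\rho_i(h)w_i,g_i]$ is $p_i$-good.

We obtain special points $\eta_\nu\to\alpha$ in $\mathcal B$ such that $p_i$ is good for $Z_i(\eta_\nu)$, for all $i$ and $\nu$. Put $y_\nu=[\eta_\nu,g]$.

**Step 5: $Z_i(\eta_\nu)\in\mathcal M(V(y_\nu))$ for large $\nu$.** Suppose not. Then for infinitely many $\nu$ there is a special subdomain $D'_\nu\supsetneq D_i(\eta_\nu)$ with $[D'_\nu,g_i]\subset V(y_\nu)$. The set $\{\eta_\nu\}\times D'_\nu$ lies in an analytic component of the preimage of a member of $\mathcal M(I)$.

The set $\mathcal M(I)$ is finite, by Theorem A for $S^{M+1}$. So these components form a locally finite family. Those just chosen meet a fixed compact set, because $D_i(\eta_\nu)\to D_i$. One component $\mathcal D$ therefore occurs infinitely often.

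Then $\mathcal D$ contains $\{\alpha\}\times D_i$, and its fibres have dimension greater than $\dim D_i$. Its fibre over $\alpha$ gives a special subvariety of $V(a)=V$ that strictly contains $Z_i$. This is a contradiction.

**Step 6: counting.** Fix $l$, and consider only the $Z_i$ of dimension $l$. A general linear space of codimension $l$ meets their union transversally in $\sum\deg Z_i$ distinct smooth points. Transversal intersections persist when $\alpha$ is replaced by $\eta_\nu$ and the linear space is slightly perturbed. So for large $\nu$,
$$\sum_{\dim Z_i=l}\deg Z_i\ \le\ \deg\bigcup_{\dim Z_i=l}Z_i(\eta_\nu).$$

The variety $V(y_\nu)$ is cut out over $\overline{\mathbb Q}$ in degree $\delta$. By Steps 4 and 5, each $Z_i(\eta_\nu)$ is counted in Theorem 3.4 for $V(y_\nu)$ at some prime $p\le(2\delta)^C$. Therefore
$$\sum_i\deg Z_i\le\sum_{p\le(2\delta)^C}p^C\delta^n\le(2\delta)^C.\qquad∎$$

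## 7. Arbitrary Shimura varieties

Let $S_0$ be a geometric component of any Shimura variety, for example $\mathcal A_g$ or $Y(1)^n$, with a Baily–Borel embedding. Raising the level gives a finite cover $S_1\to S_0$ and a finite étale map $\varphi$ from $S_1$ onto a component of some $S$ as in §1.1. Let $b=\deg\varphi$. The polarizations agree on $S_1$ up to powers. We measure $\operatorname{disc}$ and $\Delta$ on images in $S$, and we let $C$ depend also on these fixed maps and polarizations.

Let $V_1\subset S_1$ be the preimage of $V\subset S_0$. The components of the preimage of a member of $\mathcal M(V)$ lie in $\mathcal M(V_1)$, so it suffices to treat $V_1$.

For $1\le j\le b$, let $V^{(j)}\subset S$ be the set of points with at least $j$ preimages in $V_1$. Write the equations of $V_1$ as sections of one power of $\varphi^*L$. Then $V^{(j)}$ is cut out in its component by the top $j$ elementary symmetric functions, along the fibres of $\varphi$, of all linear combinations of these equations. So $\delta$ and $d$ grow only by bounded factors.

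Let $Z_1\in\mathcal M(V_1)$ and $Z=\varphi(Z_1)$. Take $j$ maximal with $Z\subset V^{(j)}$. We claim that $Z\in\mathcal M(V^{(j)})$.

Indeed, suppose that $Z\subset Z'\subset V^{(j)}$ with $Z'$ special. A general point of $Z$ has exactly $j$ preimages in $V_1$, so the $j$ local sheets over $Z'$ through these preimages all lie in $V_1$. Hence a component of $\varphi^{-1}Z'$ containing $Z_1$ lies in $V_1$. Maximality of $Z_1$ forces $Z'=Z$.

Applying our results to $V^{(1)},\dots,V^{(b)}$ shows that the bound $C\delta^n(\log3d\delta)^C$ and the complexity bounds of Theorem A, together with Theorem B, hold for every Shimura variety.

## References

[AV] F. Amoroso, E. Viada, *Small points on subvarieties of a torus*, Duke Math. J. 150 (2009).

[Bi1] G. Binyamini, *Some effective estimates for André–Oort in $Y(1)^n$*, arXiv:1809.05302.

[Bi2] G. Binyamini, *Point counting for foliations over number fields*, Forum Math. Pi 10 (2022).

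[Bi3] G. Binyamini, *Log-Noetherian functions*, arXiv:2405.16963.

[BK] Yu. Bilu, L. Kühne, *Linear equations in singular moduli*, IMRN (2020).

[BMZ] Yu. Bilu, D. Masser, U. Zannier, *An effective "theorem of André" for CM-points on a plane curve*, Math. Proc. Cambridge Philos. Soc. 154 (2013).

[BSY] G. Binyamini, H. Schmidt, A. Yafaev, *Lower bounds for Galois orbits of special points on Shimura varieties: a point-counting approach*, arXiv:2104.05842.

[CP] M. Chardin, P. Philippon, *Régularité et interpolation*, J. Algebraic Geom. 8 (1999).

[CT] Cureton and Thorner, preprint on the quasi-Riemann hypothesis for Dedekind zeta functions (October 2026); statement as quoted in [Li].

[DJK] C. Daw, A. Javanpeykar, L. Kühne, *Effective estimates for the degrees of maximal special subvarieties*, arXiv:1812.04341.

[Ed] B. Edixhoven, *Special points on the product of two modular curves*, Compositio Math. 114 (1998).

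[EMMV] M. Einsiedler, G. Margulis, A. Mohammadi, A. Venkatesh, *Effective equidistribution and property (τ)*, J. Amer. Math. Soc. 33 (2020).

[Fo] G. Fowler, *A uniform effective André–Oort result*, arXiv:2609.18934.

[Kü] L. Kühne, *An effective result of André–Oort type*, Ann. of Math. 176 (2012).

[KY] B. Klingler, A. Yafaev, *The André–Oort conjecture*, Ann. of Math. 180 (2014).

[La] R. Lazarsfeld, *Positivity in Algebraic Geometry I, II*, Springer, 2004.

[Li] B. Liu, *Zero-free half-planes for Hecke L-functions over number fields and Quasi-Riemann Hypothesis*, arXiv:2610.26835.

[LO] J. Lagarias, A. Odlyzko, *Effective versions of the Chebotarev density theorem*, in Algebraic Number Fields, Academic Press, 1977.

[Ma] C. Martínez, *The number of maximal torsion cosets in subvarieties of tori*, arXiv:1509.05898.

[Mi] J. Milne, *Introduction to Shimura varieties*, Clay Math. Proc. 4 (2005).

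[Mo1] B. Moonen, *Linearity properties of Shimura varieties I*, J. Algebraic Geom. 7 (1998).

[Mo2] B. Moonen, *Linearity properties of Shimura varieties II*, Compositio Math. 114 (1998).

[Mu] D. Mumford, *Hirzebruch's proportionality theorem in the non-compact case*, Invent. Math. 42 (1977).

[OAI] OpenAI, *The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane Re s > 7/8*, preprint (September 2026).

[Pi] J. Pila, *O-minimality and the André–Oort conjecture for $\mathbb C^n$*, Ann. of Math. 173 (2011).

[PST] J. Pila, A. Shankar, J. Tsimerman, with an appendix by H. Esnault and M. Groechenig, *Canonical heights on Shimura varieties and the André–Oort conjecture*, arXiv:2109.08788.

[Sc1] T. Scanlon, *Automatic uniformity*, IMRN (2004).

[Sc2] T. Scanlon, *Local André–Oort conjecture for the universal abelian variety*, arXiv:math/0409066.

[Ts1] J. Tsimerman, *Brauer–Siegel for arithmetic tori and lower bounds for Galois orbits of special points*, arXiv:1103.5619.

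[Ts2] J. Tsimerman, *The André–Oort conjecture for $\mathcal A_g$*, Ann. of Math. 187 (2018).

[UY1] E. Ullmo, A. Yafaev, *Nombre de classes des tores de multiplication complexe et bornes inférieures pour les orbites galoisiennes de points spéciaux*, Bull. Soc. Math. France 143 (2015).

[UY2] E. Ullmo, A. Yafaev, *A characterization of special subvarieties*, Mathematika 57 (2011).

[UY3] E. Ullmo, A. Yafaev, *Galois orbits and equidistribution of special subvarieties: towards the André–Oort conjecture*, Ann. of Math. 180 (2014).

[Wa] H.-C. Wang, *Discrete nilpotent subgroups of Lie groups*, J. Differential Geom. 3 (1969).
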